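\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\bS}{\mathbb S}
\newcommand{\e}{\varepsilon}\newcommand{\om}{\omega}\newcommand{\ph}{\varphi}
\newcommand{\pa}{\partial}\newcommand{\ii}{{\rm i}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}
\newcommand{\sL}{\mathsf L}\newcommand{\sN}{\mathsf N}\newcommand{\sR}{\mathsf R}
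\newcommand{\sM}{\mathsf M}\newcommand{\sH}{\mathsf H}\newcommand{\sr}{\mathsf r}
\newcommand{\sa}{\mathsf a}\newcommand{\sbb}{\mathsf b}
\newcommand{\ta}{\mathtt a}\newcommand{\tA}{\mathtt A}
\newcommand{\fd}{\mathfrak d}\newcommand{\fz}{\mathfrak z}\newcommand{\fc}{\mathfrak c}

\begin{document}
\title{\bf Large KdV tori in the gravity water waves equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We prove that most periodic multi-solitons of KdV, with any number of phases and of any size, persist as exact quasi-periodic solutions of the two-dimensional gravity water waves equations in sufficiently shallow water. These solutions are linearly stable, and they follow the KdV solution for all times. KAM theory therefore applies to the singular limit from which KdV is derived.

\tableofcontents

\section{Introduction}

The Korteweg--de Vries (KdV) equation
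\begin{equation}\label{kdv}
\pa_tu+\tfrac32\,u\,\pa_xu+\tfrac16\,\pa_x^3u=0
\end{equation}
was introduced to describe long gravity waves on a shallow layer of water. On the circle it has the {\it finite gap} solutions, or {\it periodic multi-solitons}, in which several nonlinear wave trains run through each other forever. For a single solitary wave or wave train, it has been known since the 1950s that the water waves equations have an exact solution of nearly the same shape \cite{FH,Li}. For two or more wave trains, the classical theorems say that \eqref{kdv} is accurate on a long but finite time interval \cite{Cr,KN,SW,AL,La}.

KAM theory shows that finite gap solutions survive regular Hamiltonian perturbations of \eqref{kdv}. This is due to Kuksin \cite{Ku} and Kappeler--P\"oschel \cite{KP} in the semilinear case, and to Berti--Kappeler--Montalto \cite{BKM} in the quasi-linear case. The water waves equations, however, are a {\it singular} perturbation of KdV. The corrections contain derivatives of every order. At high frequency the dispersion has order $1/2$ and is weaker than the nonlinearity. There is also a second family of waves, moving in the opposite direction. This paper shows that the finite gap solutions survive nevertheless; see Theorem \ref{main}.

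We use the dimensionless variables of the KdV regime \cite{La}. The period is $2\pi$, the amplitude is of order $\e$ times the depth, and the ratio of depth to wavelength is $\sqrt\e/2\pi$. The fluid occupies the region $-1<z<\e\eta(t,x)$, $x\in\T:=\R/2\pi\Z$. Given $\psi$, let $\Phi$ solve
$$
\e\Phi_{xx}+\Phi_{zz}=0,\qquad \Phi|_{z=\e\eta}=\psi,\qquad \Phi_z|_{z=-1}=0,
$$
and put $G(\eta)\psi:=(\e^{-1}\Phi_z-\e\eta_x\Phi_x)|_{z=\e\eta}$. The Euler equations for an irrotational fluid with a free surface and no surface tension are equivalent to \cite{Za,CS}
\begin{equation}\label{ww}
\pa_t\eta=G(\eta)\psi,\qquad
\pa_t\psi=-\eta-\frac\e2\psi_x^2+\frac{\e^2}2\,\frac{(G(\eta)\psi+\e\eta_x\psi_x)^2}{1+\e^3\eta_x^2}\,.
\end{equation}

\noindent{\it $\bS_+$-gap solutions.} Fix positive integers $k_1<\dots<k_d$, and let $\bS_+=\{k_1,\dots,k_d\}$ and $k=(k_1,\dots,k_d)$. The solutions of \eqref{kdv} with zero mean whose open gaps are those of $\bS_+$ are, up to a phase,
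\begin{equation}\label{fg}
u(t,x)=q(kx-\om t;I),\qquad \om=\om(I),\qquad I\in\R^d_{>0}.
\end{equation}
Here $q(\cdot;I)$ is an even analytic function on $\T^d$ and $I$ is the vector of the actions; see Section \ref{s:kdv}. We write $\|\cdot\|_s$ for the norm of $H^s(\T^d)$, and $[q^2]$ for the average of $q^2$.

\begin{theorem}\label{main}
Let $\bS_+$ be any finite set of positive integers, let $\Xi\subset\R^d_{>0}$ be any compact set, and let $s\ge d+4$ and $\varpi>0$. There are $C,\e_0>0$ such that for every $\e\in(0,\e_0)$ there is a measurable set $\Xi_\e\subset\Xi$, with $|\Xi\setminus\Xi_\e|\le\varpi$, for which the following holds. For every $I\in\Xi_\e$ the equations \eqref{ww} have a solution of the form
$$
(\eta,\psi_x)(t,x)=(\eta_\e,v_\e)\big(k(x-ct)-\e\,\om(I)\,t\big),
$$
where $\eta_\e,v_\e\in H^s(\T^d)$ are even, the components of $ck+\e\om(I)$ are rationally independent, and
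$$
\|\eta_\e-q(\cdot;I)\|_s+\|v_\e-q(\cdot;I)\|_s\le C\e,\qquad \big|c-1-\e^2[q^2]\big|\le C\e^3 .
$$
This solution is linearly stable.
\end{theorem}

We add some remarks.
\begin{description}
\item[(R1)] With $u$ as in \eqref{fg}, the theorem gives
$$\sup_{t\in\R,\ x\in\T}|\eta(t,x)-u(\e t,x-ct)|\le C\e .$$
So, after a correction of order $\e^2$ to the speed of the frame, the KdV approximation holds for all times. No value of $\e<\e_0$ is excluded. Letting $\varpi$ tend to zero slowly with $\e$ gives sets of asymptotically full measure on which $\eta_\e,v_\e\to q$.
\item[(R2)] Neither $d$ nor the size of $q$ is restricted, so the Ursell number may be as large as one likes. For $d\ge2$ the wave is not steady in any moving frame.
\item[(R3)] Linear stability has its usual meaning in KAM theory. On $2\pi$-periodic perturbations with zero mean, a quasi-periodic change of variables turns the linearized equations into uncoupled harmonic oscillators and a constant nilpotent block of size $2d$. The block accounts for changes of the phases and of the actions.
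\item[(R4)] We do not treat pairs of counter-propagating finite gap solutions, and $\e_0$ depends on $s$.
\end{description}

\noindent The theorem compares with earlier work as follows.
\begin{enumerate}
\item In \cite{Ku,KP,BKM}, and in the long time stability results \cite{KM2,Hu}, the equation is KdV plus a small term. In the first three works the normal frequencies remain of size $j^3$, and the analysis of small divisors rests on this. For \eqref{ww} this is true only when $|j|\ll\e^{-1/2}$. From this theory we use only properties of the unperturbed equation, in particular the expansions of Kappeler--Montalto \cite{KM} on which \cite{BKM} is built.
\item Time periodic standing water waves were constructed in \cite{PT,IPT,AB}. Quasi-periodic standing waves were constructed in \cite{BM,BBHM}, and quasi-periodic traveling waves in \cite{BFM,BFM2,FG,FMT}; see the survey \cite{Be}. All of these bifurcate from the flat surface. The amplitude is small once the depth is fixed, and the leading term is a sum of linear waves. In Theorem \ref{main} the amplitude and the depth tend to zero together, and the leading term is a fully nonlinear solution of KdV. We know of no earlier construction of quasi-periodic water waves in this regime.
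\item The results \cite{Cr,KN,SW,AL} apply to general initial data, for times of order $1/\e$. Theorem \ref{main} applies to special data, for all times.
\end{enumerate}

\noindent{\it Ideas of the proof.} As in \cite{BFM,FG} we look for traveling waves, that is, functions on $\T^d$. The main task is to diagonalize the linearized operator, divided by $\e$, with estimates that are uniform in $\e$. We first use the good unknown \cite{La} and pass to Lagrangian coordinates, which we include among the unknowns. After that there are two constructions.
\begin{itemize}
\item For wave numbers $|j|\le\e^{-1/10}$, approximate Floquet solutions are built from those of KdV.
\item For $|j|>\e^{-1/10}$ they are built by a WKB method. It covers at once the shallow, the intermediate and the deep water range. It uses the flow of a pseudo-differential operator of order $1/2$, as in \cite{AB,BM,BBHM}, but with the exact dispersion relation in the homological equation.
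\end{itemize}
The two families need not be matched. We use them as the columns of a single operator, which turns out to be invertible. The remainder is small and is removed by a KAM scheme of the type in \cite{BBM}. Finally we run a Newton scheme with approximate solutions of the linearized equation, in the spirit of Moser \cite{Mo}. The corrections are defined by least squares and the truncations grow slowly, so that no tame estimates for the inverse are needed.

\medskip
\noindent{\it Notation.} We put $\mu:=\sqrt\e$ and $\jap y:=(1+|y|^2)^{1/2}$. For $f=\sum f_\ell e^{\ii\ell\cdot\theta}$ on $\T^d$ let
$$\|f\|_{s,\varsigma}^2:=\sum\jap\ell^{2s}e^{2\varsigma|\ell|}|f_\ell|^2,\qquad \|f\|_s:=\|f\|_{s,0}.$$
For $s\ge d$ the space $H^{s,\varsigma}$ is a Banach algebra, uniformly in $\varsigma\ge0$. The projector on $|\ell|\le N$ is $P_N$, and $f$ has {\it degree} $\le N$ if $P_Nf=f$.

We identify $f$ with the function $f(\ph+kx)$ of $(\ph,x)\in\T^d\times\T$. Thus $\pa:=\pa_x=k\cdot\pa_\theta$ and $\pa_\ph=\pa_\theta$. We write $D=-\ii\pa$ and $D_\ph=-\ii\pa_\ph$. The projector $\Pi$ removes the average in $x$, that is, the harmonics with $k\cdot\ell=0$. We say that $f$ has {\it zero mean} if $\Pi f=f$. The function $\fc$ is a smooth even cut-off, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. We fix
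$$
\tau_0:=d+1,\qquad \tau:=110\,\tau_0,\qquad s_*:=10(d+3),\qquad s_1:=2s_*,\qquad \delta:=\e^{1/20}.
$$

\section{Preliminaries}

\subsection{Symbols}\label{s:symb}

A {\it symbol} is a family of matrices $A_\ell(j)$, with $\ell\in\Z^d$ and $j\in\Z$. It defines the operators
$$
A(\ph)\,e^{\ii jx}=\sum_\ell A_\ell(j)\,e^{\ii\ell\cdot\ph}e^{\ii(j+k\cdot\ell)x}.
$$
These are the families for which translating $x$ by $y$ amounts to translating $\ph$ by $ky$. We call $j$ the {\it column}. The matrix $A_\ell(j)$ maps a fiber over $j$ to a fiber over $j+k\cdot\ell$, and the dimension of the fibers may depend on $j$. We have
\begin{equation}\label{prod}
(AB)_\ell(j)=\sum_{\ell'+\ell''=\ell}A_{\ell'}(j+k\cdot\ell'')B_{\ell''}(j),\qquad
(A^*)_\ell(j)=A_{-\ell}(j+k\cdot\ell)^*,\qquad [D_\ph,A]_\ell=\ell A_\ell .
\end{equation}
A symbol acts on functions on $\T^d$ by $(Af)_\ell=\sum A_{\ell-\ell'}(k\cdot\ell')f_{\ell'}$. {\it Pointwise} operations, such as the product $A\cdot B$ and the conjugate $\bar A$, refer to the function $\sum A_\ell(j)e^{\ii\ell\cdot\theta}$ of $(\theta,j)$.

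A symbol is {\it even}, or {\it odd}, if it is real and $A_{-\ell}(-j)=\pm A_\ell(j)$. A sequence $(f_\ell)$ is even, or odd, if it is real and $f_{-\ell}=\pm f_\ell$. Real even functions are even sequences, and real odd functions are $\ii$ times odd sequences.

Let $\rho(j):=\jap{\mu j}^{-1/2}$, so that $\jap j^{-1}\le\rho^2\le1$. A {\it weight} is a function $w=c\jap j^a\rho^b$, where $c>0$ may depend on $\e$. Weights satisfy $w(j+h)\lesssim\jap h^Cw(j)$, uniformly in $\e$. Put
$$|A|_{w,r}:=\sum_\ell\jap\ell^r\sup_j|A_\ell(j)|/w(j).$$

\smallskip\noindent{\bf Convention.} Our objects depend on $\e$ and on a point $p$ of the metric spaces $\cP_s$ defined in \eqref{Ps}. An upper bound is understood in the following sense. There is $s$ such that, for $\e$ small, the bound holds on $\cP_s$ with a constant independent of $\e$, {\it both for the object and for its difference quotients in $p$}. The constant and the threshold for $\e$ may depend on the numbers $\gamma,R$ in \eqref{Ps}, but $s$ does not. For functions, $O(\e^n)$ refers in this sense to each Sobolev norm. Only finitely many bounds are used in the end.

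\smallskip
We write $A\in\cM_r(w)$ if $|A|_{w,r}\lesssim1$, and $A\in\cM(w)$ if this holds for each $r$. With $\Delta$ the difference operator in $j$, we write $A\in\cS(w)$ if $\Delta^nA\in\cM(w\jap j^{-n})$ for each $n$. We write $A\in\cS^0(w)$ if, in addition, the harmonics of $A$ with $k\cdot\ell=0$ form a symbol in $\cS(\e w)$.

\begin{lemma}\label{calc}{\bf (Calculus)}
(i) $\cS(w)\cS(w')\subset\cS(ww')$, $\ \cM_r(w)\cM(w')\subset\cM_r(ww')$ and $\cM_r(1)\cM_r(w)\subset\cM_r(w)$.\\
(ii) If $A\in\cS(w)$ and $B\in\cS(w')$ are scalar, then $AB-A\cdot B$ and $[A,B]$ lie in $\cS(ww'/\jap j)$, and $A^*-\bar A\in\cS(w/\jap j)$.\\
(iii) If $A\in\cM(w)$ and $c,\iota>0$, the part of $A$ in the region $\jap\ell\ge c\jap j^\iota$ lies in $\cM(w\jap j^{-M})$ for each $M$.\\
(iv) The class $1+\e\cS^0(1)$ is stable under composition, pointwise products and pointwise powers. If $A$ and $B$ are Fourier multipliers plus elements of $\e\cS^0$, the errors in (ii) lie in the corresponding classes $\e\cS^0$.
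\end{lemma}
\begin{proof}
Use \eqref{prod}, the Leibniz rule, and the bound $|A_\ell(j+h)-A_\ell(j)|\lesssim\jap h^C\sup_{j'}|\Delta A_\ell(j')|\jap{j'}w(j')^{-1}\cdot w(j)/\jap j$. Powers of $h=k\cdot\ell''$ are absorbed by the decay in $\ell''$. Item (iii) trades decay in $\ell$ for decay in $j$. For (iv), expand in a power series. The terms linear in the $\cS^0$ symbols preserve the harmonic $\ell$, and the other terms carry a factor $\e^2$.
\end{proof}

By (iii), replacing $A$ by $\Pi A\Pi$ is a harmless error. From Section \ref{s:ai} on, all operators act on functions with zero mean.

The flat surface gives the multipliers
$$T_0(j):=\frac{\tanh\mu j}{\mu j},\qquad \lambda(j):=j\,T_0(j)^{1/2},$$
and $T_0^a\in\cS(\rho^{2a})$ for $a\in\R$. Rescaling from $\mu=1$ shows that, for real $\xi$,
\begin{equation}\label{lam}
\begin{gathered}
0<\lambda'\le1,\qquad \lambda'\lesssim\rho,\qquad 1-\lambda'(\xi)\asymp\min(\e\xi^2,1),\\
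|\pa_\xi^n(1-\lambda')|\lesssim\min(\e\xi^2,1)\,|\xi|^{-n},\qquad \lambda(\xi)=\xi-\tfrac\e6\xi^3+O(\e^2|\xi|^5).
\end{gathered}
\end{equation}

\subsection{Flows and banded operators}

\begin{lemma}\label{flow}{\bf (Flows)}
Let $\chi\in\cS(\delta/\rho)$ be scalar with $\chi+\chi^*\in\cS(1)$, and let $\chi'$ be another such symbol. For $|t|\le1$ the flow $e^{t\chi}$ is well defined and bounded on each $H^n(\T)$. For $A\in\cM(w)$ and $r\in\mathbb N$,
$$
e^{-t\chi'}Ae^{t\chi}\in\cM_r(w\rho^{-r-d-2}),\qquad e^{t\chi}-1\in\cM_r(\delta\rho^{-r-d-3}).
$$
\end{lemma}
\begin{proof}
Let $L^2_w$ be the space of $f(x)$ with $w(D)f\in L^2$. By Schur's test, $\cM(w')$ maps $L^2_{ww'}$ to $L^2_w$. The operator $w(D)\chi w(D)^{-1}-\chi$ lies in $\cS(1)$. So energy estimates, applied to Galerkin approximations, define $e^{t\chi}$ and bound it on each $L^2_w$.

By Duhamel's formula, each derivative in $\ph$, and a difference quotient in $p$, costs a factor $\rho^{-1}$. Hence $\pa_\ph^\alpha(e^{-t\chi'}Ae^{t\chi})$ and its difference quotients map $L^2_{w\rho^{-|\alpha|-1}}$ to $L^2$. Apply this to $e^{\ii jx}$ with $|\alpha|\le r+d+1$ to get the first claim. The second follows from $e^{t\chi}-1=\int_0^te^{t'\chi}\chi\,dt'$.
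\end{proof}

We call an operator $\mathcal O$ on sequences {\it $r$-banded} if its matrix satisfies
$$
|\mathcal O(\ell,\ell')|\lesssim\jap{\ell'}^2\quad\text{for all }\ell,\ell',\qquad
|\mathcal O(\ell,\ell')|\lesssim\jap\ell^{-r}\quad\text{for }|\ell|>2|\ell'|.
$$
No Lipschitz bound is required here. Symbols in $\cM_r(1)$ are $r$-banded. The following are $r$-banded for each $r$:
\begin{itemize}
\item symbols in $\cM(\jap j^2)$;
\item the flows of Lemma \ref{flow}, because $\rho^{-1}\le\jap j^{1/2}$;
\item the maps $f\mapsto g\,f\circ\cK$, with $g=O(1)$ and $\cK={\rm id}+O(\e)$. Indeed the phase $\ell'\cdot\cK(\theta)-\ell\cdot\theta$ has gradient of size $\ge|\ell|/4$ when $|\ell|>2|\ell'|$, and one integrates by parts.
\end{itemize}

\begin{lemma}\label{band}
Let $\mathcal O$ be a product of at most ten $r$-banded operators, and let $0\le s\le r-s_*$. Then $\|\mathcal Of\|_s\lesssim\|f\|_{s+s_*}$. If $f$ has degree $\le N$, then
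$$\|(1-P_{2^{10}N})\mathcal Of\|_s\lesssim N^{s+s_*-r}\|f\|_0 .$$
\end{lemma}
\begin{proof}
For one factor, summing the entries gives $\|\mathcal Of\|_s\lesssim\|f\|_{s+d+3}$ and $\|(1-P_{2N})\mathcal OP_Nf\|_s\lesssim N^{s+d-r}\|f\|_0$. For a product, insert $P_{2^iN}$ after the $i$-th factor and telescope.
\end{proof}

\subsection{The Dirichlet--Neumann operator}

Let $v=\psi_x$, and let $T(\eta)v:=\int_{-1}^{\e\eta}\Phi_x\,dz$ be the flux. Then $G(\eta)\psi=-\pa\,T(\eta)v$ and $T(0)=T_0(D)$. Put
\begin{equation}\label{BV}
B:=\frac{G(\eta)\psi+\e\eta_xv}{1+\e^3\eta_x^2},\qquad V:=v-\e^2B\eta_x .
\end{equation}
The shape derivative formula \cite[Chapter 3]{La} reads
\begin{equation}\label{shape}
d_\eta(G(\eta)\psi)[\hat\eta]=-\e^2G(\eta)(B\hat\eta)-\e\,\pa(V\hat\eta).
\end{equation}
More generally, parametrize the surface by $\alpha\mapsto(\alpha+\e b(\alpha),\e\eta(\alpha))$. Let $T[b,\eta]$ map $d\psi/d\alpha$ to the flux, regarded as a function of $\alpha$. We take $b$ and $\eta$ to be functions on $\T^d$, evaluated at $\ph+k\alpha$.

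\begin{lemma}\label{DN}
The following hold uniformly in $\mu\in(0,1]$ and $\varsigma\ge0$.\\
(i) For $s\ge d$, the map $\e\eta\mapsto T(\eta)$ is holomorphic and bounded on a ball of $H^{s+2,\varsigma}$ around $0$, with values in the bounded operators on $H^{s,\varsigma}$.\\
(ii) For each $r$, the map $(\e\pa b,\e\eta)\mapsto T[b,\eta]-T_0$ is holomorphic and bounded on a ball of some $H^s$ around $0$, for the norm $\sum_{n\le r}\mu^{-n}|\Delta^n\cdot|_{\rho^r,r}$.\\
(iii) The linear part $\e T_1$ of this map satisfies, on functions with zero mean,
$$\pa T_1=\pa\big(\eta+\e T_0\pa\,\eta\,\pa T_0+b\,\pa T_0-T_0\pa\,b\big).$$
\end{lemma}
\begin{proof}
We use a vortex sheet and its mirror image. Multiply heights by $\mu$ and put the bottom on the real axis. Then $\Phi$ is harmonic and the surface is $Z(\alpha)=\alpha+\e b+\ii\mu(1+\e\eta)$. For a real periodic density $\Gamma$ let
$$
f(Z)=\frac1{8\ii\mu}\int_\R\Big[\frac1{\sinh\frac\pi{4\mu}(Z-Z(\alpha'))}-\frac1{\sinh\frac\pi{4\mu}(Z-\overline{Z(\alpha')})}\Big]\Gamma(\alpha')\,d\alpha' .
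$$
This function is periodic, holomorphic in the fluid and real on the bottom, so it is a complex velocity. By Plemelj's formula, $d\psi/d\alpha={\rm Re}(fZ_\alpha)=(\frac12+\mathsf K)\Gamma$. The flux is $\mu^{-1}$ times the stream function, and we denote it by $\mathsf S\Gamma$. With $\alpha'=\alpha-\mu y$,
\begin{align*}
\mathsf K\Gamma(\alpha)&=\frac18\int_\R{\rm Im}\Big[\frac{1+\e g(0)}{\sinh\frac\pi4y(1+\e g(y))}-\frac{1+\e g(0)}{\sinh\frac\pi4(y+2\ii+\e\tilde g(y))}\Big]\Gamma(\alpha-\mu y)\,dy,\\
\mathsf S\Gamma(\alpha)&=-\frac1{2\pi}\int_\R\log\Big|\frac{\tanh\frac\pi8y(1+\e g(y))}{\tanh\frac\pi8(y+2\ii+\e\tilde g(y))}\Big|\,\Gamma(\alpha-\mu y)\,dy,
\end{align*}
where
$$
g(y)=\int_0^1(\pa b+\ii\mu\pa\eta)(\alpha-t\mu y)\,dt,\qquad
\tilde g(y)=y\int_0^1\pa b(\alpha-t\mu y)\,dt+\ii\big(\eta(\alpha)+\eta(\alpha-\mu y)\big).
$$
For $b=\eta=0$ these are $\mathsf K_0=\frac12{\rm sech}(2\mu D)$ and $\mathsf S_0=\tanh(2\mu D)/(2\mu D)$.

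Subtract the flat kernels, and expand in powers of $\e g(0)$, $\e g(y)$, $\e\tilde g(y)/\jap y$ and their conjugates. The series have a fixed radius of convergence. Their coefficients decay exponentially in $y$, together with their derivatives. They are smooth in $y$, except for the pole at $y=0$ of the first term of $\mathsf K$. That term is $\phi(y)/y$ with $\phi(0)=4/\pi$ real, so its imaginary part is $\int_0^1{\rm Im}\,\phi'(ty)\,dt$, which is smooth.

Translations are isometries of the algebra $H^{s,\varsigma}$. Hence $\mathsf K-\mathsf K_0$ and $\mathsf S-\mathsf S_0$ have the form $\int\kappa(y,\theta)\Gamma(\theta-\mu yk)\,dy$. The kernel $\kappa$ decays exponentially in $y$ with values in this algebra, is holomorphic in $(\e\pa b,\e\eta)$, and vanishes when these vanish. Each derivative in $y$ costs one derivative of the data. The symbol is $\int\kappa_\ell(y)e^{-\ii\mu jy}dy$, so both differences have the properties stated in (i) and (ii).

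Now invert $\frac12+\mathsf K$ by a Neumann series around $\frac12+\mathsf K_0$. For (i) do so in the bounded operators. For (ii) do so in the Banach algebra with norm $\sum_{n\le r}\mu^{-n}|\Delta^n\cdot|_{1,2r}$. Both claims then follow from
$$T[b,\eta]-T_0=\big(\mathsf S-\mathsf S_0-T_0(\mathsf K-\mathsf K_0)\big)\big(\tfrac12+\mathsf K\big)^{-1}.$$
In (iii), the terms in $\eta$ come from \eqref{shape} at the flat surface. The terms in $b$ come from changing variables in $T_0$.
\end{proof}

\section{Integrable features of KdV}\label{s:kdv}

Let $\bS=\bS_+\cup(-\bS_+)$ and $\bS^\bot=\Z\setminus(\bS\cup\{0\})$. We quote the following results, rescaled to the normalization \eqref{kdv}.

\begin{theorem}\label{known}
(i) {\rm \cite{KP,KM}} There is a real analytic symplectic diffeomorphism $\Psi^{kdv}$ from sequences $(z_j)_{j\ne0}$, $z_{-j}=\bar z_j$, onto functions with zero mean, compatible with the Sobolev scales. In these coordinates the KdV flow is $z_j\mapsto e^{-\ii\nu_jt}z_j$, where the frequencies $\nu_j=-\nu_{-j}$ depend only on the actions. Translation by $y$ is $z_j\mapsto e^{\ii jy}z_j$, and the reflection $x\mapsto-x$ is $z_j\mapsto z_{-j}$. The $L^2$ norm depends only on the actions.

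The remaining items concern the points where $z_j=0$ for $j\in\bS^\bot$ and $z_{k_i}={\rm const}\,\sqrt{I_i}\,e^{\ii\ph_i}$. The estimates are uniform for $I$ in compact subsets of $\R^d_{>0}$.\\
(ii) {\rm \cite[Section 2]{KM}, \cite[Section 3.1]{BKM}} For $j\in\bS^\bot$ one has $e^{-\ii jx}\pa_{z_j}\Psi^{kdv}=1+O(1/|j|)$ in $L^2(\T)$, together with all derivatives in $(\ph,I)$.\\
(iii) {\rm \cite[Section 3.3]{BKM}} For $j\in\bS^\bot$, both $\nu_j+j^3/6$ and $\pa_I\nu_j$ are $O(1/|j|)$.\\
(iv) {\rm \cite{BK}} The map $I\mapsto\om:=(\nu_{k_1},\dots,\nu_{k_d})$ is a local diffeomorphism.\\
(v) {\rm \cite[Proposition 15.5]{KP}} For $j,j'\in\bS^\bot$ and $\ell\ne0$, the analytic functions $\om\cdot\ell+\nu_j$ and $\om\cdot\ell+\nu_j-\nu_{j'}$ of $I$ do not vanish identically.
\end{theorem}

By (i), the value of $\Psi^{kdv}$ at these points has the form $q(\ph+kx;I)$, with $q$ even. This gives \eqref{fg}. By (iv) and compactness, we may assume that $\Xi$ is a closed ball near which $I\mapsto\om$ is a diffeomorphism. We use $\om\in\Omega:=\om(\Xi)$ as the parameter. The profile solves
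\begin{equation}\label{prof}
-\om\cdot\pa_\ph q+\pa\big(\tfrac34q^2+\tfrac16\pa^2q\big)=0 .
\end{equation}
The linearization of \eqref{prof} is $\ii\sL^{kdv}$, where $\sL^{kdv}:=-\om\cdot D_\ph+D(\frac32q+\frac16\pa^2)$.

\subsection{The Floquet operator}

Take the fiber $\C$ over $j\in\bS^\bot$, the fiber $\{0\}$ over $j\in\bS$, and the fiber $\C^d\oplus\C^d$, with basis $e_i,e_i'$, over $j=0$. In the definition of parity, the reflection acts on the last fiber by $(-1,+1)$. Define the symbol $W$ by its columns: column $j\in\bS^\bot$ is $\pa_{z_j}\Psi^{kdv}$, and
$$We_i=D_{\ph_i}q,\qquad We_i'=\pa_{\om_i}q .$$

\begin{lemma}\label{floq}
The symbol $W$ is even, $W^{\pm1}\in\cM(1)$, and $W-1\in\cM(1/\jap j)$ on the columns $j\in\bS^\bot$. Moreover
$$\sL^{kdv}W=W(-\om\cdot D_\ph+\sN^{kdv}),$$
where $\sN^{kdv}$ equals $\nu_j$ over $j\in\bS^\bot$ and $\begin{pmatrix}0&1\\0&0\end{pmatrix}$ over $j=0$.
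\end{lemma}
\begin{proof}
Differentiating the translation law gives $\pa_{z_j}\Psi^{kdv}=e^{\ii jx}w_j(\ph+kx)$. Reality gives $w_{-j}=\overline{w_j}$, and reflection gives $w_{-j}(-\theta)=w_j(\theta)$. So $W$ is an even symbol. The bounds on $W$ are Theorem \ref{known}-(ii).

Up to an invertible change of basis over $j=0$, $W$ is $d\Psi^{kdv}$, which is symplectic for the form $\int(\pa^{-1}u)v\,dx$. So the entries of $W^{-1}$ are bounded combinations of those of $W^*$, multiplied by factors $O(\jap j/\jap{j+k\cdot\ell})$. Hence $W^{-1}\in\cM(1)$.

On the columns $j\in\bS^\bot$, the conjugation formula is the linearization of the flow in Theorem \ref{known}-(i). Over $j=0$ it follows by differentiating \eqref{prof} in $\ph_i$ and in $\om_i$.
\end{proof}

\subsection{Non-resonant frequencies}

Put $\nu_0:=0$. For $0<\gamma<1$, let $\Omega_\gamma$ be the set of $\om\in\Omega$ such that, for all $\ell\ne0$,
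\begin{align}
|(\om+\e^{-1}k)\cdot\ell|&\ge\gamma\jap\ell^{-\tau_0},\label{dio}\\
|-\om\cdot\ell+\nu_j-\nu_{j'}|&\ge2\gamma\jap\ell^{-\tau_0}\quad\text{for }j,j'\in\bS^\bot\cup\{0\}\text{ with }j-j'=k\cdot\ell.\label{melk}
\end{align}

\begin{lemma}\label{meas0}
$|\Omega\setminus\Omega_\gamma|\to0$ as $\gamma\to0$, uniformly in $\e$.
\end{lemma}
\begin{proof}
Condition \eqref{dio}, and \eqref{melk} with $j=j'$, remove a set of measure $O(\gamma)$. If $j\ne j'$, Theorem \ref{known}-(iii) shows that \eqref{melk} can fail only when $j^2+j'^2\lesssim\jap\ell$. The $\nu_j$ are uniformly Lipschitz. So for large $|\ell|$ each such pair removes measure $O(\gamma\jap\ell^{-\tau_0-1})$, and the sum is $O(\gamma)$. The remaining conditions are finite in number. By Theorem \ref{known}-(v) they remove sets whose measure tends to zero.
\end{proof}

From now on $\gamma$ is fixed.

\section{Nash--Moser theorem}

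We look for $U=(\eta,v)$ as functions of $\theta=k(x-ct)-\e\om t$, with $c=1+\e^2m$ and $m\in\R$ unknown. Then
$$
\pa_t=\cD-\e^2m\,\pa,\qquad \cD:=-\pa-\e\,\om\cdot\pa_\ph .
$$
We add an unknown $\beta(\theta)$ and require $x-\e^2mt+\e\beta$ to be constant along the paths of the surface particles, whose horizontal velocity is $\e V$. So $\e^2m$ is the Stokes drift. With $B,V$ as in \eqref{BV} and $X=(\eta,v,\beta,m)$, the equations are $F(X)=0$, where
\begin{equation}\label{F}
\begin{aligned}
F_1&=\pa_t\eta+\pa\,T(\eta)v,\\
F_2&=\pa_tv+\pa\big(\eta+\tfrac\e2v^2-\tfrac{\e^2}2(1+\e^3\eta_x^2)B^2\big),\\
F_3&=\pa_t\beta+(1+\e\pa\beta)V-\e m .
\end{aligned}
\end{equation}
Throughout, $\eta$ and $v$ are real, even and have zero mean, and $\beta$ is real and odd. Then $F_1$ and $F_2$ are odd with zero mean, and $F_3$ is even. If $F_1=F_2=0$, then $\eta$ and $\psi=\pa^{-1}v+C(t)$ solve \eqref{ww} for a suitable $C(t)$.

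By Lemma \ref{DN}-(i), for $s\ge d$ and $\e$ small,
\begin{equation}\label{hol}
F\text{ is holomorphic and bounded from any given ball of }H^{s+4,\varsigma}\text{ to }H^{s,\varsigma},
\end{equation}
uniformly in $\e$ and $\varsigma$. It is affine in $\om$.

Let $X^0(\om):=(q,q,\pa^{-1}q,[q^2])$. Given $R>0$, define
\begin{equation}\label{Ps}
\cP_s:=\big\{p=(\om,X):\ \om\in\Omega_\gamma,\ X=X^0(\om)+\e Y,\ \|Y\|_s\le R\big\},
\end{equation}
with the distance $|\om-\om'|+\|Y-Y'\|_s$.

\begin{lemma}\label{start}{\bf (Approximate solution)}
For every $M$ there is $X_0(\om)$, $\om\in\Omega_\gamma$, of degree $\le1/\e$, such that $X_0=X^0+O(\e)$ and $F(X_0)=O(\e^M)$. These bounds hold in every Sobolev norm, together with the Lipschitz constants in $\om$.
\end{lemma}
\begin{proof}
Write $\eta=u+\e n$ and $v=u-\e n$, and replace $F$ by
$$
\mathcal F:=\Big(\frac{F_1+F_2}{2\e},\ \frac{F_1-F_2}{2\e},\ \Pi F_3+\frac1\e(1-\Pi)F_3\Big).
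$$
By Lemma \ref{DN} and Cauchy's estimates, $\pa Tv=\pa(v+\e\eta v+\frac\e3\pa^2v)+O(\e^2)$. Also $(1-\Pi)V=O(\e^2)$. Therefore $\mathcal F=\mathcal F^0+\e\mathcal F^1$, where $\mathcal F^1$ is holomorphic and uniformly bounded on balls, with a fixed loss of derivatives, and
\begin{align*}
\mathcal F^0_1&=-\om\cdot\pa_\ph u+\pa(\tfrac34u^2+\tfrac16\pa^2u),\\
\mathcal F^0_2&=\pa(-2n+\tfrac14u^2+\tfrac16\pa^2u),\\
\mathcal F^0_3&=u-\pa\beta+(1-\Pi)(u\,\pa\beta-\om\cdot\pa_\ph\beta-m).
\end{align*}
Since $(1-\Pi)q^2=[q^2]$ by Theorem \ref{known}-(i), $\mathcal F^0$ has a zero with $(u,\beta,m)=(q,\pa^{-1}q,[q^2])$.

Its differential $L_0$ at this zero is triangular. It is invertible on smooth functions with the stated parities, with a fixed loss of derivatives and Lipschitz dependence on $\om$. For the first equation, use Lemma \ref{floq} and \eqref{melk}, and note that at $\ell=0$ the block of $\sN^{kdv}$ maps the even vectors $e_i'$ onto the odd vectors $e_i$. The second equation gives $n$. The third gives $\Pi\beta$, and then $m$ and $(1-\Pi)\beta$ by \eqref{dio}.

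Start from the zero of $\mathcal F^0$ and subtract $L_0^{-1}\mathcal F$ repeatedly. Each step gains a factor $\e$ in all norms. Stop after $M$ steps and apply $P_{1/\e}$, which causes an error $O(\e^M)$.
\end{proof}

\begin{theorem}\label{NM}{\bf (Nash--Moser)}
For every sufficiently large $s$ there is $R$ such that, for $\e$ small, the following holds. There are a closed set $\cG_\infty\subset\Omega_\gamma$ and a map $\om\mapsto(\om,X_\infty(\om))$ from $\cG_\infty$ to $\cP_s$, Lipschitz uniformly in $\e$, with $F(X_\infty)=0$. The corresponding solutions are linearly stable, and $|\Omega_\gamma\setminus\cG_\infty|\to0$ as $\e\to0$.
\end{theorem}

Theorem \ref{main} follows from Theorem \ref{NM} and Lemma \ref{meas0}. Indeed, the map $\om\mapsto ck+\e\om$ is bi-Lipschitz on $\cG_\infty$, so removing a null set makes the frequencies rationally independent. Theorem \ref{NM} is proved in Section \ref{s:proof}.

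\section{Approximate inverse}\label{s:ai}

\subsection{The linearized operator}

Let $p\in\cP_s$. Define the diffeomorphism $\cK(\theta):=\theta+\e k\beta(\theta)$, and write $\cK^{-1}={\rm id}+\e kb$. Put
$$
\cZ(\zeta,w):=(\zeta,\ w+\e^2\pa(B\zeta)),\qquad \cB f:=(1+\e\pa\beta)\,f\circ\cK .
$$
On functions of $(\ph,x)$, composition with $\cK$ means the substitution $x\mapsto x+\e\beta$. Both maps preserve parity and zero mean. They and their inverses are $r$-banded for each $r$.

\begin{lemma}\label{lin}
One has
\begin{equation}\label{conj0}
d_U(F_1,F_2)\,\cZ\cB f=\ii\e\,\cZ\cB\,\sL f+\e\,\cZ\,\pa(F_3\,f\circ\cK),\qquad
\ii\e\,\sL:=\begin{pmatrix}\cD&\pa T\\ \pa a&\cD\end{pmatrix},
\end{equation}
where $T:=T[b,\eta\circ\cK^{-1}]$ and $a$ is a real function. The symbols $a$ and $T$ are even and, for each $M$,
\begin{equation}\label{aT}
a=1+\e q+O(\e^2),\qquad T-T_0\in\e\cS^0(\rho^M),\qquad \pa T-\pa\big(1+2\e q+\tfrac\e3\pa^2\big)\in\cM(\e^2\jap j^5).
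\end{equation}
\end{lemma}
\begin{proof}
Let $(\hat\eta,\hat v)=\cZ(\zeta,w)$. By \eqref{shape}, $dF_1=\pa_t\zeta+\e\pa(V\zeta)+\pa T(\eta)w$. The differential of the nonlinear terms under $\pa$ in $F_2$ is
$$\e V\hat v-\e^2B\,d(G(\eta)\psi)-\e^3BV\pa\hat\eta .$$
Substituting $d(G(\eta)\psi)=\pa_t\hat\eta-dF_1$ gives
$$
dF_2-\e^2\pa(B\,dF_1)=\pa_tw+\e\pa(Vw)+\pa(a_0\zeta),\qquad a_0:=1+\e^2(\pa_t+\e V\pa)B .
$$
Next, by the definition of $F_3$,
\begin{equation}\label{transp}
(\pa_t+\e V\pa)(g\circ\cK)=(\cD g)\circ\cK+\e F_3\,(\pa g)\circ\cK .
\end{equation}
Apply $\pa$ to this identity, and use $\pa(g\circ\cK)=\cB\pa g$. This gives \eqref{conj0} with $a=(a_0(1+\e\pa\beta))\circ\cK^{-1}$.

On $\cP_s$ we have $\eta\circ\cK^{-1}=q+O(\e)$ and $\pa b=-q+O(\e)$. By Lemma \ref{DN}-(ii) and Cauchy's estimates, $T-T_0-\e T_1\in\e^2\cS(\rho^M)$ and $T_1\in\cS(\rho^M)$. The $\ell$-th harmonic of $T_1$ is linear in the $\ell$-th harmonics of $\pa b$ and $\eta\circ\cK^{-1}$. These are $O(\e)$ when $k\cdot\ell=0$, so $T_1\in\cS^0(\rho^M)$. The last claim in \eqref{aT} follows from Lemma \ref{DN}-(iii).
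\end{proof}

The next proposition is proved in Sections \ref{s:red} and \ref{s:kam}. The notion of a point $p$ being {\it non-resonant up to $K$} is defined in \eqref{nonres}.

\begin{proposition}\label{almost}{\bf (Almost-invertibility of $\sL$)}
Let $r_1$ and $\ta$ be large integers. For $s$ large and $\e$ small the following holds. Let $K\ge2$, let $p\in\cP_s$ be non-resonant up to $K$, and assume $\|F\|_{s_1}\le\e^2K^{-\ta}$. Then
$$\sL\Phi=\Phi(\mathsf D+\sR),\qquad |\sR|_{1,r_1}\le K^{-2\ta/3},$$
where $\Phi$ and $\Phi^{-1}$ are products of four even $r_1$-banded operators. The operator $\mathsf D$ is a Fourier multiplier on $\T^d$. It maps even sequences of degree $\le K^{2/3}$ bijectively onto odd ones, and there $\|\mathsf D^{-1}f\|_{s'}\lesssim\|f\|_{s'+3\tau}$ for all $s'$. The constants do not depend on $K$.
\end{proposition}

\subsection{Approximate solution of the linearized equations}

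\begin{theorem}\label{AI}{\bf (Approximate inverse)}
There are $\bar s$ and $C_*$, depending only on $d$, such that the following holds for $s\ge\bar s$ and $\e$ small. Let $N\ge1/\e$, let $p\in\cP_s$ be non-resonant up to $N^2$, and assume $\|F\|_{s_1}\le N^{-C_*}$. For every $g$ of degree $\le N$ in the target space of $F$, there is $\hat X$ of degree $\le2^{30}N$ with
$$
\|\hat X\|_{s_1}\le N^{C_*}\|g\|_{s_1},\qquad \|dF[\hat X]-g\|_{s_1}\le N^{-1}\|g\|_{s_1}.
$$
\end{theorem}
\begin{proof}
Let $\|g\|_{s_1}=1$. Below, $C$ denotes exponents that depend only on $d$, and not on $r_1,\ta,s,C_*$. We call a quantity {\it negligible} if it is $O(N^{-M})$ in $H^{s_1+4}$, where $M$ can be made as large as we like by choosing $r_1$, $\ta$, $s$ and $C_*$ large, in this order. By interpolation with \eqref{hol}, $F$ is negligible, even in $H^{s_1+5}$. So are the parts of $\pa U$ and $\pa\beta$ with $|\ell|>N$.

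\smallskip\noindent{\sc The first two equations.} Apply Proposition \ref{almost} with $K=N^2$, and let $\Theta:=\cZ\cB\Phi$. For a real odd $f$ of degree $\le N$ with zero mean, put
$$
u[f]:=\Theta h,\qquad h:=\mathsf D^{-1}P_{2^{10}N}\,\Theta^{-1}f/(\ii\e).
$$
This function is real and even. By Lemma \ref{band},
\begin{equation}\label{unif}
\|u[f]\|_{s'}\lesssim\e^{-1}\|f\|_{s'+2s_*+3\tau}\qquad(0\le s'\le r_1-2s_*-3\tau).
\end{equation}
By \eqref{conj0},
$$
d_U(F_1,F_2)\,u[f]-f=-\Theta(1-P_{2^{10}N})\Theta^{-1}f+\ii\e\,\Theta\sR h+\e\cZ\pa\big(F_3\,(\Phi h)\circ\cK\big).
$$
All three terms are negligible if $\|f\|_{s_1}\le N^C$; for the first, use Lemma \ref{band}.

The derivative of $(F_1,F_2)$ in $m$ is $-\e^2\pa U$. Put $u_*:=u[P_N\pa U]$ and
$$\hat U:=u[(g_1,g_2)]+\e^2\hat m\,u_* .$$
Then the first two equations hold up to negligible terms, for any $\hat m$ with $|\hat m|\le N^C$.

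\smallskip\noindent{\sc The third equation.} It reads
$$
(\pa_t+\e V\pa)\hat\beta=f_3,\qquad f_3:=g_3-(1+\e\pa\beta)\big(dV[\hat U]-\e\hat m\big).
$$
By \eqref{BV} and \eqref{shape}, $dV[\hat U]-\hat v$ is given by a symbol in $\e^2\cM(\jap j^2)$. We choose $\hat m$ so that $f_3\circ\cK^{-1}$ has zero average on $\T^d$, that is, so that $\int(1+\e\pa\beta)f_3\,d\theta=0$. The coefficient of $\hat m$ in this equation is
$$
\e\int(1+\e\pa\beta)^2\,d\theta-\e^2\int(1+\e\pa\beta)^2\,dV[u_*]\,d\theta .
$$
Since $u_*$ has zero mean and $\|u_*\|_{d+2}\lesssim1/\e$ by \eqref{unif}, the second term is $O(\e^2)$. So $\hat m$ is uniquely determined and $|\hat m|\le N^C$. Put
$$\hat\beta:=\big(\cD^{-1}P_{2^{20}N}(f_3\circ\cK^{-1})\big)\circ\cK .$$
By \eqref{dio}, $\|\hat\beta\|_{s_1}\le N^C$. By Lemma \ref{band}, the part of $f_3\circ\cK^{-1}$ that was cut off is negligible. So, by \eqref{transp}, the third equation holds up to negligible terms.

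Finally, Lemma \ref{band} shows that truncating $\hat U$ and $\hat\beta$ to degree $\le2^{30}N$ changes them by negligible amounts. By \eqref{hol}, $dF$ maps $H^{s_1+4}$ boundedly to $H^{s_1}$. This completes the proof.
\end{proof}

\section{Reduction of $\sL$ up to a small remainder of negative order}\label{s:red}

Fix an integer $r$. We use the weights
$$\Lambda(j):=\jap j\rho(j),\qquad E(j):=\jap j^2\rho(j)^4\asymp\min(\jap j^2,1/\e).$$
For $j\ne0$ we have $\Lambda\asymp|\lambda(j)|$, and always $\Lambda\ge\jap j^{1/2}\ge\rho^{-1}$. For $\sigma=\pm$ put
$$h^\sigma(j):=\frac{\sigma\lambda(j)-j}\e,\qquad \sH_0^\sigma:=-\om\cdot D_\ph+h^\sigma(D).$$
The sign $+$ labels the waves that move to the right. By \eqref{lam},
\begin{equation}\label{gap}
|h^+(j)-h^+(j')|\gtrsim|j-j'|\min(j^2+j'^2,1/\e),\qquad |h^-(j)-h^-(j')|\ge|j-j'|/\e .
\end{equation}
All transformations below are even, and all conjugates of $\sL$ are odd. This is clear from the formulas and will not be repeated.

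\subsection{Decoupling of the two directions of propagation}

\begin{lemma}\label{ric}
There are scalar symbols $Y^\pm$ such that $\sM:=\begin{pmatrix}1&1\\Y^+&Y^-\end{pmatrix}$ satisfies $\sM\in\cM(\rho^{-1})$, $\sM^{-1}\in\cM(1)$ and
$$
\sM^{-1}\sL\sM={\rm diag}(\sH_0^++\sr^+,\ \sH_0^-+\sr^-)+\cM(\jap j^{-2}\rho^{r+d+2}),
$$
where $\sr^\sigma\in\cS^0(\Lambda)$ and $\sr^\sigma-(\sr^\sigma)^*\in\cS^0(\jap j\rho^2)$. Moreover $\sM^{-1}-\sM_0^{-1}\in\cM(\e\jap j^2)$, where $\sM_0:=\begin{pmatrix}1&1\\1&-1\end{pmatrix}$.
\end{lemma}
\begin{proof}
For any scalar symbol $Y$,
$$
\ii\e\sL\binom1Y=\binom1Y(\cD+\pa TY)+\binom0{{\rm Ric}(Y)},\qquad {\rm Ric}(Y):=\pa a+[\cD,Y]-Y\pa TY .
$$
Define, by pointwise operations followed by the projections $\Pi$,
$$
Y_0:=\sigma(a/T)^{1/2},\qquad Y_{n+1}:=Y_n+\frac{{\rm Ric}(Y_n)}{2\ii\sigma j\,(aT)^{1/2}}\,.
$$
By \eqref{aT} and Lemma \ref{calc}, $Y_0\in\sigma T_0^{-1/2}(1+\e\cS^0(1))$ and ${\rm Ric}(Y_0)\in\e\cS^0(\rho^{-1})$. We claim that
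$${\rm Ric}(Y_n)\in\e\cS^0(\rho^{-1}\Lambda^{-n}).$$
Assume this up to $n$. Then $\hat Y:=Y_{n+1}-Y_n\in\e\cS^0(\rho^{-1}\Lambda^{-n-1})$, and
$$
{\rm Ric}(Y_{n+1})={\rm Ric}(Y_n)-\hat Y\pa TY_n-Y_n\pa T\hat Y+[\cD,\hat Y]-\hat Y\pa T\hat Y .
$$
The first three terms cancel if the products are taken pointwise and $Y_n$ is replaced by $Y_0$. These two replacements have relative sizes $\jap j^{-1}$ and $\Lambda^{-1}$. The last two terms are no larger than $\hat Y$. This proves the claim.

Take $Y^\sigma:=Y_n$ with $n=r+d+7$. Then $\sM$ is the flat matrix, with entries $\pm T_0^{-1/2}$ in the second row, times an element of $1+\e\cS(1)$. A Neumann series gives the claims on $\sM^{-1}$. Finally $\cD+\pa TY^\sigma=\ii\e(\sH_0^\sigma+\sr^\sigma)$, with
$$\sr^\sigma=\sigma\lambda(j)\,\frac{a^{1/2}-1}\e+\cS^0(\jap j\rho^2).$$
The first term is a real function of $(\theta,j)$, so Lemma \ref{calc}-(ii) gives the bound on $\sr^\sigma-(\sr^\sigma)^*$.
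\end{proof}

\subsection{Elimination of the $\theta$-dependence at high frequencies}

Fix $\sigma$ and drop it from the notation. By \eqref{prod}, $[\sH_0,A]_\ell(j)=\fd_\ell(j)A_\ell(j)$, where
$$\fd_\ell(j):=-\om\cdot\ell+h(j+k\cdot\ell)-h(j).$$
Let $\iota:=1/(2\tau_0+7)$ and $\bar\jmath:=j+k\cdot\ell/2$. Define $\vartheta_0:=0$ and, for $\ell\ne0$,
$$
\vartheta_\ell(j):=\fc\big(\jap\ell/|\bar\jmath|^\iota\big)\big(1-\fc(\delta\bar\jmath)\big).
$$
We write $\vartheta A$ for the entrywise product and put $\cI A:=-\vartheta A/\fd$. Then $[\sH_0,\cI A]=-\vartheta A$.

\begin{lemma}\label{hom}
The map $\cI$ sends $\cS(w)$ to $\cS(w)$, and $\cS^0(w)$ to $\cS(w/E)$. Moreover $\cI A$ is supported in $|j|\ge1/(2\delta)$, and $(\cI A)^*=-\cI(A^*)$.
\end{lemma}
\begin{proof}
If $k\cdot\ell=0$, then $\fd=-\om\cdot\ell$, and we use \eqref{dio} and $\e\lesssim1/E$. Let $k\cdot\ell\ne0$. We claim that, for real $j$ in the support of $\vartheta_\ell$,
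\begin{equation}\label{low}
|\fd_\ell(j)|\gtrsim\jap\ell^{-\tau_0-1}E(j).
\end{equation}
If $\jap\ell\le cE(j)$ with $c$ small, this follows from \eqref{gap}. Otherwise $E(j)\lesssim\jap\ell\lesssim|j|^\iota$. Since $|j|$ is large, this forces $E(j)\asymp1/\e$, and so $1/\e\lesssim\jap\ell$. Then
$$
\e^{-1}|\lambda(j+k\cdot\ell)-\lambda(j)|\lesssim\jap\ell\,\e^{-5/4}|j|^{-1/2}\lesssim\jap\ell^{9/4-1/(2\iota)}\le\jap\ell^{-\tau_0-1}.
$$
As $\ell$ is large, \eqref{dio} gives $|\fd_\ell(j)|\ge\frac\gamma2\jap\ell^{-\tau_0}$. This proves \eqref{low}.

By \eqref{lam}, $|\pa_j^n\fd_\ell|\lesssim\jap\ell E\jap j^{-n}$ on the support for $n\ge1$, and $\pa_\om\fd_\ell=-\ell$. So $\vartheta/\fd$ obeys the estimates of $\cS(1/E)$ up to powers of $\jap\ell$, which the decay of $A$ absorbs. Finally, the substitution $(\ell,j)\mapsto(-\ell,j+k\cdot\ell)$ preserves $\vartheta$ and changes the sign of $\fd$. This gives the formula for the adjoint.
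\end{proof}

For $|j|\gtrsim1/\delta$ we have $\jap j^{-1}\rho^{-2}\lesssim\delta+\mu\lesssim\delta$. Hence
\begin{gather*}
\chi_1:=\cI\sr\in\cS(\delta/\rho),\qquad \chi_1+\chi_1^*=\cI(\sr-\sr^*)\in\cS(\delta),\\
\sr':=[\sr-\tfrac12\vartheta\sr,\chi_1]\in\cS(\delta),\qquad \chi_2:=\cI\sr'\in\cS(\delta).
\end{gather*}
So Lemma \ref{flow} applies to $\chi:=\chi_1+\chi_2$.

We expand $e^{-\chi}(\sH_0+\sr)e^\chi$ by Taylor's formula in ${\rm ad}\,A:=[A,\chi]$. We have
$${\rm ad}(\sH_0+\sr)=-\vartheta(\sr+\sr')+[\sr,\chi]\in\cS(\Lambda).$$
Each further commutator gains a factor $\delta/(\rho\jap j)\le\delta\rho$. Hence ${\rm ad}^n(\sH_0+\sr)\in\cS(\delta\rho^{n-2})$ for $n\ge2$. The terms with $n\le2$ add up to
$$
\sH_0+(1-\vartheta)(\sr+\sr')+[\sr-\tfrac12\vartheta\sr,\chi_2]-\tfrac12[\vartheta\sr',\chi]+\tfrac12[[\sr,\chi],\chi].
$$
The last three terms lie in $\cS(\delta\rho)$, and so do the terms with $n\ge3$. By Lemma \ref{flow}, the integral remainder of order $n=r+d+5$ lies in $\cM_r(\delta\rho)$.

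Let $P^{\rm lo}$ and $P^{\rm hi}$ be the projectors on $|j|\le\delta^{-2}$ and on $|j|>\delta^{-2}$. On the high columns, and for $\ell\ne0$, we have $\vartheta=1$ unless $\jap\ell\gtrsim|j|^\iota$. So by Lemma \ref{calc}-(iii) only the harmonic $\ell=0$ of $(1-\vartheta)(\sr+\sr')$ is not in $\cM(\delta\rho)$ there. The remainder in Lemma \ref{ric} is conjugated with the help of Lemma \ref{flow}. Writing $\chi$ now for ${\rm diag}(\chi^+,\chi^-)$, we obtain
\begin{equation}\label{high}
e^{-\chi}\sM^{-1}\sL\sM e^\chi\,P^{\rm hi}={\rm diag}\big(\sH_0^\sigma+\sr_0^\sigma(D)+\sr_0'^{\,\sigma}(D)\big)P^{\rm hi}+\cM_r(\delta\rho).
\end{equation}
Here $\sr_0^\sigma\in\cS(\e\Lambda)$ and $\sr_0'^{\,\sigma}\in\cS(\delta)$ are the harmonics $\ell=0$.

\subsection{The low frequencies}

By \eqref{aT},
$$
\sM_0^{-1}\sL\sM_0=-\om\cdot D_\ph+{\rm diag}(0,-2D/\e)+\mathsf Q+\cM(\e\jap j^5),\qquad
\mathsf Q:=D\begin{pmatrix}\frac32q+\frac16\pa^2&-\frac12q-\frac16\pa^2\\[2pt] \frac12q+\frac16\pa^2&-\frac32q-\frac16\pa^2\end{pmatrix}.
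$$
The upper left entry is that of $\sL^{kdv}$. Define $\mathsf C\in\cM(\jap j^2)$ by
$$
\mathsf C_{++}=0,\quad \mathsf C_{+-}=-\tfrac12\mathsf Q_{+-}D^{-1},\quad \mathsf C_{-+}=\tfrac12D^{-1}\mathsf Q_{-+},\quad
(\mathsf C_{--})_\ell(j)=-\frac{3(j+k\cdot\ell)}{4\,k\cdot\ell}\,q_\ell .
$$
The last entry is set to zero when $k\cdot\ell=0$, where $q_\ell=0$. Then
$$[{\rm diag}(0,-2D),\mathsf C]+\mathsf Q={\rm diag}(\mathsf Q_{++},D^3/6).$$
By Lemma \ref{floq}, the symbol $\Gamma:=\sM_0(1+\e\mathsf C)(W\oplus1)$ therefore satisfies
\begin{equation}\label{lowc}
\sL\Gamma=\Gamma\Big(-\om\cdot D_\ph+\sN^{kdv}\oplus\big(-2D/\e+D^3/6\big)\Big)+\cM(\e\jap j^5)
\end{equation}
on the low columns.

\subsection{The normal form}

The components of the fibers are labeled by the {\it indices} $\sa=(j,\sigma)$, where $j=j_\sa\ne0$, and $j\notin\bS$ if $\sigma=+$. There is one more index, $\sa=0$, for the block of size $2d$; we regard it as $(0,+)$. Put $n_0=\fz_0:=0$ and, for $\sa\ne0$,
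$$
n_\sa:=h^\sigma(j)+\fz_\sa,\qquad
\fz_\sa:=\begin{cases}\nu_j+j^3/6&|j|\le\delta^{-2},\ \sigma=+,\\ 0&|j|\le\delta^{-2},\ \sigma=-,\\ \sr_0^\sigma(j)+\sr_0'^{\,\sigma}(j)&|j|>\delta^{-2}.\end{cases}
$$
Let $\sN$ equal $n_\sa$ on the index $\sa\ne0$, and the block of $\sN^{kdv}$ on $\sa=0$. By \eqref{lam}, on the low columns $\sN$ differs from the normal form in \eqref{lowc} by $O(\e|j|^5)=O(\e^{1/2})$.

If $\sa,\sbb$ have the same sign $\sigma$ and $j_\sa-j_\sbb=h$, then
\begin{equation}\label{z}
|\fz_\sa|\lesssim1+\e\Lambda(j_\sa),\qquad |\fz_\sa-\fz_\sbb|\lesssim1+\e|h|,\qquad |\fz_\sa-\fz_\sbb|\lesssim\jap h^2\rho(j_\sbb).
\end{equation}
Indeed, $\fz_\sa-\sr_0^\sigma(j_\sa)$ is bounded and $|\Delta\sr_0^\sigma|\lesssim\e\rho$, which gives the first two bounds. The third follows from the symbol estimates if $|j_\sbb|\ge2\delta^{-2}$ and $|h|\le|j_\sbb|/2$. Otherwise $\jap h\rho(j_\sbb)\gtrsim1$, and it follows from the second. By our convention, \eqref{z} includes the Lipschitz bounds in $p$.

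\begin{proposition}\label{normal}
Define
$$\widetilde W:=e^{-\chi}\sM^{-1}\Gamma P^{\rm lo}+P^{\rm hi},\qquad \Phi_0:=\sM e^\chi\widetilde W .$$
Then $\widetilde W^{\pm1}-(W\oplus1)^{\pm1}\in\cM_r(\delta)$, and
$$\sL\Phi_0=\Phi_0(-\om\cdot D_\ph+\sN+\sR_0),\qquad \sR_0\in\cM_r(\delta\rho).$$
\end{proposition}
\begin{proof}
On the low columns $\rho\asymp1$, so there we may insert any power of $\rho$ in a weight. There, $\sM^{-1}\Gamma-W\oplus1\in\cM(\e\jap j^2)$, and Lemma \ref{flow} bounds $e^{-\chi}-1$. On the high columns, $W-1\in\cM(\delta)$. Hence $\widetilde W-W\oplus1\in\cM_r(\delta)$, and a Neumann series inverts $\widetilde W$.

The low columns of $\Phi_0$ are those of $\Gamma$, and its high columns are those of $\sM e^\chi$. The operator $-\om\cdot D_\ph+\sN$ commutes with $P^{\rm lo}$. So \eqref{lowc} and \eqref{high} give
$$
\sL\Phi_0-\Phi_0(-\om\cdot D_\ph+\sN)=\mathsf E^{\rm lo}+\sM e^\chi\,\mathsf E^{\rm hi},
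$$
with $\mathsf E^{\rm lo}\in\cM(\e^{1/2}\rho^M)$ for each $M$, and $\mathsf E^{\rm hi}\in\cM_r(\delta\rho)$. By Lemmas \ref{calc} and \ref{flow},
$$\sR_0=\widetilde W^{-1}(e^{-\chi}\sM^{-1}\mathsf E^{\rm lo}+\mathsf E^{\rm hi})\in\cM_r(\delta\rho).\qedhere$$
\end{proof}

\section{KAM reduction of the linearized operator}\label{s:kam}

A triple $(\ell,\sa,\sbb)$ is {\it admissible} if $j_\sa-j_\sbb=k\cdot\ell$ and it is not of the form $(0,\sa,\sa)$. Its divisor is
$$\fd_{\ell\sa\sbb}:=-\om\cdot\ell+n_\sa-n_\sbb .$$
We call the triple {\it far} if $\sa$ and $\sbb$ have opposite signs and $\Lambda(j_\sbb)\ge C_1\jap\ell$, where $C_1$ is a large constant. For opposite signs,
$$|h^\sigma(j_\sa)-h^{-\sigma}(j_\sbb)|\ge2\big(|\lambda(j_\sbb)|-|k\cdot\ell|\big)/\e .$$
Together with \eqref{z}, this gives the following alternative.
\begin{equation}\label{far}
\begin{aligned}
&\text{For far triples, }|\fd|\gtrsim\Lambda(j_\sbb)/\e\text{, and }1/\fd\text{ is uniformly Lipschitz in }p.\\
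&\text{For the others, the Lipschitz constant of }n_\sa-n_\sbb\text{ is }O(1+\e\jap\ell).
\end{aligned}
\end{equation}
Both \eqref{z} and \eqref{far} remain true if $n_\sa$ is changed by $O(\rho(j_\sa))$. Far triples do not involve the index $0$.

Let $r_1$ be large and $\ta\ge12\tau+2$. Apply Section \ref{s:red} with $r=r_1+2\ta$, and put $K_\nu:=2^{(3/2)^\nu}$.

\begin{theorem}\label{KAM}{\bf (Almost reducibility)}
For $s$ large and $\e$ small there are odd symbols $\sN_\nu,\sR_\nu$ and even symbols $\Psi_\nu$, $\nu\ge0$, defined on all of $\cP_s$, with $\sN_0=\sN$, $\Psi_0=1$, and the following properties.

(i) The symbol $\sN_\nu$ equals a real number $n_\sa^\nu$ on each index $\sa\ne0$, and a matrix $\begin{pmatrix}0&\mathsf A_\nu\\ \mathsf B_\nu&0\end{pmatrix}$ on $\sa=0$. Uniformly in $\nu$,
$$
|\sR_\nu|_{\rho,r_1}+|\sN_{\nu+1}-\sN_\nu|_{\rho,0}\lesssim\delta^{3/4}K_\nu^{-\ta},\qquad |\Psi_\nu^{\pm1}-1|_{\rho,r_1}\lesssim\delta^{3/4}.
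$$
Let $n_\sa^\infty:=\lim n_\sa^\nu$ and $n_0^\infty:=0$, and let $\fd^\infty$ be the corresponding divisors. We say that $p$ is {\rm non-resonant up to $K$} if
\begin{equation}\label{nonres}
|\fd^\infty_{\ell\sa\sbb}(p)|\ge\tfrac\gamma2\jap\ell^{-\tau}\quad\text{for all admissible triples with }|\ell|\le K .
\end{equation}

(ii) Let $p$ be non-resonant up to $K$, and assume $\|F\|_{s_1}\le\e^2K^{-\ta}$. Then, whenever $K_\nu\le K$,
\begin{equation}\label{conjnu}
\sL\,\Phi_0\Psi_\nu=\Phi_0\Psi_\nu(-\om\cdot D_\ph+\sN_\nu+\sR_\nu),\qquad |\mathsf B_\nu|\lesssim\delta^{3/4}K_\nu^{-\ta}.
\end{equation}
No Lipschitz bound is claimed in (ii).
\end{theorem}

\begin{proof}
{\sc Definition of the sequence.} Suppose that $\sN_\nu$ and $\sR_\nu$ are given. Let $[\sR_\nu]$ be the part of $\sR_\nu$ with $\ell=0$ and $\sa=\sbb$, and let $\sR_\nu^>$ be the part with $|\ell|>K_\nu$. By parity, $\sN_{\nu+1}:=\sN_\nu+[\sR_\nu]$ has the form stated in (i).

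On the entry $(\ell,\sa,\sbb)$ of a symbol, the commutator with $-\om\cdot D_\ph+\sN_\nu$ acts as the linear map
$$\mathcal A:\ Z\mapsto-(\om\cdot\ell)Z+\sN_{\nu,\sa}Z-Z\sN_{\nu,\sbb}.$$
Put $L_\ell:=L\jap\ell^{3\tau}$, with $L$ a large constant, and define the regularized inverse
$$\mathcal A^\flat:=\fc(\|\mathcal A^{-1}\|/L_\ell)\,\mathcal A^{-1},$$
which is zero if $\mathcal A$ is singular. Its norm is at most $2L_\ell$. It is Lipschitz in $\mathcal A$ with constant $O(L_\ell^2)$, because $1/\|\mathcal A^{-1}\|$ is $1$-Lipschitz. By \eqref{far}, $\mathcal A^\flat=O(\jap\ell^{\tau_1})$ together with its Lipschitz constant in $p$, where $\tau_1:=6\tau+1$.

Let $\Upsilon:=-\mathcal A^\flat\sR_\nu$ on the admissible triples with $|\ell|\le K_\nu$, and $\Upsilon:=0$ elsewhere. Define
$$
\Psi_{\nu+1}:=\Psi_\nu(1+\Upsilon),\qquad
\sR_{\nu+1}:=(1+\Upsilon)^{-1}\big(\sR_\nu^>+\sR_\nu\Upsilon-\Upsilon[\sR_\nu]\big).
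$$
If $\mathcal A^\flat=\mathcal A^{-1}$ on all these triples, then
\begin{equation}\label{step}
(-\om\cdot D_\ph+\sN_\nu+\sR_\nu)(1+\Upsilon)=(1+\Upsilon)(-\om\cdot D_\ph+\sN_{\nu+1}+\sR_{\nu+1}).
\end{equation}

\smallskip\noindent{\sc Proof of (i).} Let $x_\nu$ and $y_\nu$ be the norms $|\sR_\nu|_{\rho,r_1}$ and $|\sR_\nu|_{\rho,r}$, including the Lipschitz constants. Since $\rho\le1$, \eqref{prod} gives
$$|AB|_{\rho,r'}\lesssim|A|_{\rho,r'}|B|_{\rho,0}+|A|_{\rho,0}|B|_{\rho,r'}.$$
The corresponding norms of $\Upsilon$ are $O(K_\nu^{\tau_1}x_\nu)$ and $O(K_\nu^{\tau_1}y_\nu)$. So, as long as $K_\nu^{\tau_1}x_\nu$ is small,
$$
x_{\nu+1}\le C\big(K_\nu^{-2\ta}y_\nu+K_\nu^{\tau_1}x_\nu^2\big),\qquad y_{\nu+1}\le Cy_\nu .
$$
We have $x_0\le y_0\le C\delta$ and $\ta\ge2\tau_1$, and $C^\nu K_\nu^{-\ta/2}$ is bounded. For $\delta$ small, induction gives $y_\nu\le C^{\nu+1}\delta$ and $x_\nu\le\delta^{3/4}K_\nu^{-\ta}$. This proves (i), and shows that $\Psi_\nu$ converges.

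\smallskip\noindent{\sc Proof of (ii).} The identity in \eqref{conjnu} holds for $\nu=0$ by Proposition \ref{normal}. Assume it for some $\nu$ with $K_\nu\le K$. We first deduce the bound on $\mathsf B_\nu$ from the invariance of the equations under translations of $\theta$. Let
$$f_i:=\cB^{-1}\cZ^{-1}D_{\ph_i}U,\qquad g_i:=(\Phi_0\Psi_\nu)^{-1}f_i .$$
We have $d_U(F_1,F_2)[D_{\ph_i}U]=D_{\ph_i}(F_1,F_2)$. So \eqref{conj0} and Lemma \ref{band} give
$$
\|(-\om\cdot D_\ph+\sN_\nu+\sR_\nu)g_i\|_0\lesssim\e^{-1}\|F\|_{s_1}\le\e K_\nu^{-\ta}.
$$
Next, $f_i=\sM_0(D_{\ph_i}q,0)+O(\e)$. By Lemmas \ref{flow} and \ref{ric}, Proposition \ref{normal} and (i), it follows that $g_i=e_i+O(\delta^{3/4})$ in $H^0$. The sequence $g_i$ is odd. Hence its coefficient at $\ell=0$ lies in the span of $e_1,\dots,e_d$, and these $d$ coefficients form a basis close to the standard one. The coefficient $\ell=0$ of the last estimate now gives $|\mathsf B_\nu|\lesssim\delta^{3/4}K_\nu^{-\ta}$.

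Let $|\ell|\le K_\nu$. By (i) and \eqref{nonres}, the divisors formed with $n^\nu_\sa$ have modulus at least $\frac\gamma4\jap\ell^{-\tau}$. The map $\mathcal A$ is such a divisor, plus a bounded map whose cube vanishes, plus $O(|\mathsf B_\nu|)$. Since $\ta\ge3\tau$, we get $\|\mathcal A^{-1}\|\le L_\ell$ for a suitable $L=L(\gamma)$. Thus $\mathcal A^\flat=\mathcal A^{-1}$, and \eqref{step} gives the identity for $\nu+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{almost}]
Take the largest $\nu$ with $K_\nu\le K$, so that $K_\nu>K^{2/3}$. Put
$$\Phi=\sM\,e^\chi\,\widetilde W\,\Psi_\nu,\qquad \sR=\sR_\nu,\qquad \mathsf D=-\om\cdot D_\ph+\sN_\nu .$$
On the harmonic $\ell$, the operator $\mathsf D$ acts as $-\om\cdot\ell+\sN_\nu$ on the fiber over $k\cdot\ell$. For $0<|\ell|\le K_\nu$ its inverse is $O(\jap\ell^{3\tau})$, by the last paragraph of the previous proof applied to the triples $(\ell,\sa,0)$. For $\ell=0$ it maps even vectors to odd vectors by the matrix $\mathsf A_\nu=1+O(\delta^{3/4})$.
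\end{proof}

\section{Proof of Theorem \ref{NM}}\label{s:proof}

\subsection{The Nash--Moser iteration}

Fix $s\ge\bar s$, and then $\tA$ large in terms of $s$, $C_*$ and $\tau$. Put
$$
N_0:=1/\e,\qquad N_{n+1}:=N_n^{1+1/(2\tA)},\qquad \widetilde N_n:=N_n^{1+1/(4\tA)} .
$$
For $\e$ small, $2^{30}\widetilde N_n\le N_{n+1}$. We write $\|\cdot\|^{\rm lip}$ for Lipschitz constants in $\om$. Let $X_0$ be given by Lemma \ref{start} with $M=2\tA+1$, and choose $R$ larger than $1+\sup\|X_0-X^0\|_s/\e$.

We construct closed sets $\Omega_\gamma=\cG_0\supset\cG_1\supset\cdots$ and maps $X_n$ on $\cG_n$, of degree $\le N_n$, such that
\begin{gather}
\|F(X_n)\|_{s_1}\le N_n^{-2\tA},\qquad \|F(X_n)\|_{s_1}^{\rm lip}\le N_n^{-\tA},\label{P1}\\
\|X_n-X_{n-1}\|_s+\|X_n-X_{n-1}\|_s^{\rm lip}\le N_{n-1}^{-\tA/2}\qquad(n\ge1).\label{P2}
\end{gather}
For $n=0$ this is Lemma \ref{start}. Suppose that it holds up to $n$. Then $p_n(\om):=(\om,X_n(\om))$ lies in $\cP_s$ and is Lipschitz, uniformly in $n$ and $\e$.

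Let $\cG_{n+1}$ be the set of $\om\in\cG_n$ such that
\begin{equation}\label{Gn}
|\fd^\infty_{\ell\sa\sbb}(p_n(\om))|\ge\gamma\jap\ell^{-\tau}\quad\text{for all admissible triples with }\widetilde N_{n-1}^2<|\ell|\le\widetilde N_n^2 .
\end{equation}
For $n=0$ we take all $|\ell|\le\widetilde N_0^2$.

For $\om\in\cG_{n+1}$, the point $p_n(\om)$ is non-resonant up to $\widetilde N_n^2$. Indeed, consider a triple that is not far and was treated at a step $n'<n$, so that $|\ell|\le N_{n'}^3$. By \eqref{far} and \eqref{P2}, its divisor has moved since then by
$$O(\jap\ell\,\e^{-1}N_{n'}^{-\tA/2})\le\tfrac\gamma2\jap\ell^{-\tau}.$$
So Theorem \ref{AI} applies with $N=\widetilde N_n$.

Let $L$ be the restriction of $dF(X_n)$ to the vectors of degree $\le2^{30}N$. We use the Hilbert norm $\|\cdot\|_{s_1}$ on both sides. Put
$$\alpha:=N^{-C_*-1},\qquad \mathcal T:=(L^*L+\alpha^2)^{-1}L^* .$$
Then $\mathcal Tg$ minimizes $\|L\hat X-g\|_{s_1}^2+\alpha^2\|\hat X\|_{s_1}^2$ over $\hat X$. Comparing with the vector given by Theorem \ref{AI}, we get
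\begin{equation}\label{ls}
\|(1-L\mathcal T)g\|_{s_1}\le2N^{-1}\|g\|_{s_1}\qquad\text{for }g\text{ of degree}\le N .
\end{equation}
By \eqref{hol} and the formula for $\mathcal T$, the norms and Lipschitz constants of $L$, $\mathcal T$ and $L\mathcal T$ are at most $N_n^{C}$, where $C$ depends only on $C_*$. Define
$$\hat X:=-\mathcal TP_NF(X_n),\qquad X_{n+1}:=X_n+\hat X .$$
By \eqref{P1}, $\|\hat X\|_{s_1}\le N_n^{C-2\tA}$ and $\|\hat X\|_{s_1}^{\rm lip}\le2N_n^{C-\tA}$. Since $\hat X$ has degree $\le N_n^2$, this gives \eqref{P2} at step $n+1$ when $\tA$ is large. Next,
$$
F(X_{n+1})=(1-L\mathcal T)P_NF(X_n)+(1-P_N)F(X_n)+Q,
$$
where $Q$ is the quadratic Taylor remainder. We estimate the three terms in $H^{s_1}$.
\begin{itemize}
\item By \eqref{ls}, the first term is at most $2\widetilde N_n^{-1}N_n^{-2\tA}$. Its Lipschitz constant is at most $2\widetilde N_n^{-1}N_n^{-\tA}+N_n^{C-2\tA}$.
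\item Since $X_n$ has degree $\le N_n$, it is bounded and Lipschitz in $H^{s_1+4,\varsigma}$ with $\varsigma=1/N_n$. By \eqref{hol}, the second term and its Lipschitz constant are $O(e^{-\widetilde N_n/N_n})$, hence at most $N_n^{-3\tA}$.
\item By \eqref{hol}, $Q$ is $O(N_n^{2C+16-4\tA})$, and its Lipschitz constant is $O(N_n^{2C+16-3\tA})$.
\end{itemize}
We have $N_{n+1}^{-2\tA}=N_n^{-2\tA-1}$ and $N_{n+1}^{-\tA}=N_n^{-\tA-1/2}$, while $\widetilde N_n/N_n\ge\e^{-1/(4\tA)}$ is large. So \eqref{P1} holds at step $n+1$.

On $\cG_\infty:=\bigcap\cG_n$, the sequence $X_n$ converges to a Lipschitz map $X_\infty$ with $(\om,X_\infty)\in\cP_s$ and $F(X_\infty)=0$.

\subsection{Measure estimates}

Each $\ell$ occurs in \eqref{Gn} for exactly one $n$. Let $\mathcal R_\ell\subset\cG_n$ be the set that it removes. Far triples remove nothing, so we ignore them. Recall that \eqref{z} and \eqref{far} hold for $n_\sa^\infty$. Put $\ell_\e:=\e^{-1/(40\tau_0)}$.

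\begin{lemma}
If $\jap\ell\le\ell_\e$, then $\mathcal R_\ell$ is empty.
\end{lemma}
\begin{proof}
If $\sa=\sbb$, the divisor is $-\om\cdot\ell$ with $k\cdot\ell=0$, and we use \eqref{dio}.

Let $\sa\ne\sbb$ have the same sign. By \eqref{gap} and \eqref{z}, $|\fd^\infty|\ge1$ unless the sign is $+$ and $j_\sa^2+j_\sbb^2\lesssim\jap\ell$. In that case both wave numbers are low, and $\fd^\infty$ differs from the divisor in \eqref{melk} by $O(\delta^{3/4})=O(\e^{3/80})$. This is smaller than $\gamma\jap\ell^{-\tau_0}$, which is at least $\gamma\e^{1/40}$.

Let the signs be opposite. As the triple is not far, $\Lambda(j_\sbb)\lesssim\jap\ell\ll1/\mu$, and so $|j_\sa|,|j_\sbb|\lesssim\jap\ell$. The frequency with sign $+$ is then $O(\jap\ell^3)$, while the one with sign $-$ has modulus at least $1/(2\e)$. Hence $|\fd^\infty|\ge1$.
\end{proof}

\begin{lemma}
If $\jap\ell>\ell_\e$, then $|\mathcal R_\ell|\lesssim\jap\ell^{-d-1}$.
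\end{lemma}
\begin{proof}
Now $1/\e\le\jap\ell^{40\tau_0}$. We first count the pairs $(\sa,\sbb)$ that can violate \eqref{Gn}. For opposite signs, $\Lambda(j_\sbb)\lesssim\jap\ell$ gives $|j_\sbb|\lesssim\jap\ell^2$. For equal signs, \eqref{lam} and \eqref{z} give
$$
|\fd^\infty+(\om+\e^{-1}k)\cdot\ell|\lesssim\e^{-1}\jap\ell^2\rho(j_\sbb)\le\jap\ell^{2+50\tau_0}|j_\sbb|^{-1/2}.
$$
By \eqref{dio}, condition \eqref{Gn} therefore holds when $|j_\sbb|\ge\jap\ell^{102\tau_0+6}$. So $O(\jap\ell^{102\tau_0+6})$ pairs remain.

For each of them, by \eqref{far}, the function $\om\mapsto(n^\infty_\sa-n^\infty_\sbb)(p_n(\om))$ has Lipschitz constant $O(1+\e\jap\ell)\le|\ell|/2$. Hence, on each line parallel to $\ell$, the difference quotients of $\fd^\infty$ have modulus at least $|\ell|/2$. By Fubini's theorem, the pair removes a set of measure $O(\jap\ell^{-\tau-1})$. Since $\tau=110\tau_0$, the lemma follows.
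\end{proof}

Summing over $\ell$ gives $|\Omega_\gamma\setminus\cG_\infty|\lesssim\ell_\e^{-1}$, which tends to zero with $\e$.

\subsection{Linear stability}

Let $\om\in\cG_\infty$ and $p=(\om,X_\infty(\om))$. Then $F=0$. By the argument following \eqref{Gn}, $p$ is non-resonant up to every $K$. Letting $\nu\to\infty$ in \eqref{conjnu} gives
$$\sL\,\Phi_0\Psi_\infty=\Phi_0\Psi_\infty(-\om\cdot D_\ph+\sN_\infty),\qquad \mathsf B_\infty=0 .$$
This identity and \eqref{conj0} hold between operators on functions of $(\ph,x)$, not only on traveling waves. The operator $\Theta(\ph):=\cZ\cB\Phi_0\Psi_\infty$ and its inverse are bounded, uniformly in $\ph$, with a loss of at most two derivatives in $x$.

In the frame moving with speed $c$, substitute $(\hat\eta,\hat\psi_x)=\Theta(-\e\om t)\,g$. The linearization of \eqref{ww}, on perturbations with zero mean, becomes
$$\pa_tg+\ii\e\,\sN_\infty\,g=0 .$$
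The numbers $n_\sa^\infty$ are real, and the block over $j=0$ is nilpotent. This is the linear stability described in (R3). It completes the proof of Theorem \ref{NM}, and hence of Theorem \ref{main}.\qed

\begin{thebibliography}{99}
\bibitem{AB} T. Alazard, P. Baldi, {\it Gravity capillary standing water waves}, Arch. Ration. Mech. Anal. 217, 741--830, 2015.
\bibitem{AL} B. Alvarez-Samaniego, D. Lannes, {\it Large time existence for 3D water-waves and asymptotics}, Invent. Math. 171, 485--541, 2008.
\bibitem{BBHM} P. Baldi, M. Berti, E. Haus, R. Montalto, {\it Time quasi-periodic gravity water waves in finite depth}, Invent. Math. 214, 739--911, 2018.
\bibitem{BBM} P. Baldi, M. Berti, R. Montalto, {\it KAM for quasi-linear and fully nonlinear forced perturbations of Airy equation}, Math. Ann. 359, 471--536, 2014.
\bibitem{Be} M. Berti, {\it Long time dynamics of space periodic water waves}, arXiv:2512.22115.
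\bibitem{BFM} M. Berti, L. Franzoi, A. Maspero, {\it Traveling quasi-periodic water waves with constant vorticity}, Arch. Ration. Mech. Anal. 240, 99--202, 2021.
\bibitem{BFM2} M. Berti, L. Franzoi, A. Maspero, {\it Pure gravity traveling quasi-periodic water waves with constant vorticity}, Comm. Pure Appl. Math. 77, 2024.
\bibitem{BKM} M. Berti, T. Kappeler, R. Montalto, {\it Large KAM tori for quasi-linear perturbations of KdV}, arXiv:1908.08768.
\bibitem{BM} M. Berti, R. Montalto, {\it Quasi-periodic standing wave solutions of gravity-capillary water waves}, Mem. Amer. Math. Soc. 263, 2020.
\bibitem{BK} R. Bikbaev, S. Kuksin, {\it On the parametrization of finite-gap solutions by frequency and wavenumber vectors and a theorem of I. Krichever}, Lett. Math. Phys. 28, 115--122, 1993.
\bibitem{Cr} W. Craig, {\it An existence theory for water waves and the Boussinesq and Korteweg--de Vries scaling limits}, Comm. Partial Differential Equations 10, 787--1003, 1985.
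\bibitem{CS} W. Craig, C. Sulem, {\it Numerical simulation of gravity waves}, J. Comput. Phys. 108, 73--83, 1993.
\bibitem{FG} R. Feola, F. Giuliani, {\it Quasi-periodic traveling waves on an infinitely deep perfect fluid under gravity}, Mem. Amer. Math. Soc. 295, 2024.
\bibitem{FMT} R. Feola, R. Montalto, S. Terracina, {\it Time quasi-periodic three-dimensional traveling gravity water waves}, arXiv:2509.10318.
\bibitem{FH} K. O. Friedrichs, D. H. Hyers, {\it The existence of solitary waves}, Comm. Pure Appl. Math. 7, 517--550, 1954.
\bibitem{Hu} G. Huang, {\it Long-time stability of KdV actions near finite-gap tori under Hamiltonian perturbations}, arXiv:2610.34601.
\bibitem{IPT} G. Iooss, P. Plotnikov, J. Toland, {\it Standing waves on an infinitely deep perfect fluid under gravity}, Arch. Ration. Mech. Anal. 177, 367--478, 2005.
\bibitem{KN} T. Kano, T. Nishida, {\it A mathematical justification for Korteweg--de Vries equation and Boussinesq equation of water surface waves}, Osaka J. Math. 23, 389--413, 1986.
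\bibitem{KM} T. Kappeler, R. Montalto, {\it Normal form coordinates for the KdV equation having expansions in terms of pseudodifferential operators}, Comm. Math. Phys. 375, 2020; arXiv:1812.05391.
\bibitem{KM2} T. Kappeler, R. Montalto, {\it On the stability of periodic multi-solitons of the KdV equation}, arXiv:2009.02721.
\bibitem{KP} T. Kappeler, J. P\"oschel, {\it KdV \& KAM}, Springer, 2003.
\bibitem{Ku} S. Kuksin, {\it Analysis of Hamiltonian PDEs}, Oxford University Press, 2000.
\bibitem{La} D. Lannes, {\it The Water Waves Problem: Mathematical Analysis and Asymptotics}, Amer. Math. Soc., 2013.
\bibitem{Li} W. Littman, {\it On the existence of periodic waves near critical speed}, Comm. Pure Appl. Math. 10, 241--269, 1957.
\bibitem{Mo} J. Moser, {\it A rapidly convergent iteration method and non-linear partial differential equations I}, Ann. Scuola Norm. Sup. Pisa 20, 265--315, 1966.
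\bibitem{PT} P. Plotnikov, J. Toland, {\it Nash--Moser theory for standing water waves}, Arch. Ration. Mech. Anal. 159, 1--83, 2001.
\bibitem{SW} G. Schneider, C. E. Wayne, {\it The long-wave limit for the water wave problem I. The case of zero surface tension}, Comm. Pure Appl. Math. 53, 1475--1535, 2000.
\bibitem{Za} V. Zakharov, {\it Stability of periodic waves of finite amplitude on the surface of a deep fluid}, J. Appl. Mech. Tech. Phys. 9, 190--194, 1968.
\end{thebibliography}
\end{document}
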